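# Sharp volume bounds for balls from the injectivity radius, and volume growth without conjugate points

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine, in every dimension and with no curvature assumption, the optimal lower bound for the volume of a ball whose radius is at most the injectivity radius. In particular, we prove the conjecture of Berger and Croke that a ball of radius at most half the injectivity radius has at least the volume of a round hemisphere of the same radius. The same method shows that every complete simply connected manifold without conjugate points has an asymptotic volume ratio in $[1,\infty]$, equal to $1$ only for Euclidean space. It also extends the Burago–Ivanov theorem from periodic to almost periodic metrics.

## 1. Introduction

Throughout, $M$ is a smooth, complete, connected Riemannian manifold of dimension $n\ge2$. Balls are open, $\alpha_j$ is the volume of the unit $j$-sphere, and $\omega_n=\alpha_{n-1}/n$.

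Chen and Ge [CG] proved that a Riemannian plane satisfying the parallel axiom is Euclidean. Their proof reduces the problem to the area-growth theorem of Bangert and Emmerich [BE], which rests on the Gauss–Bonnet formula. Behind that theorem lies a general question: how much volume is forced by the sole assumption that geodesics minimize? We answer its local and asymptotic forms in all dimensions.

### The local problem

Berger's isoembolic inequality [Be2] states that a closed manifold with $\operatorname{inj}(M)\ge\pi$ has volume at least $\alpha_n$. Its local version is a long-standing conjecture, going back to Berger and Croke; see [CK, §6] and [CCLW, Conjecture 1.1]. It asserts that
$$\operatorname{Vol}B(p,R)\ge \frac{\alpha_n}{2}\Big(\frac{2R}{\pi}\Big)^n\quad\text{if }R\le\tfrac12\operatorname{inj}(M),\qquad
\operatorname{Vol}B(p,R)\ge \alpha_n\Big(\frac R\pi\Big)^n\quad\text{if }R\le\operatorname{inj}(M),$$
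with equality only for hemispheres and spheres, respectively. To our knowledge it was open even for $n=2$. The best previous results are these.

- Non-sharp bounds are due to Berger [Be1] for $n\le3$ and Croke [Cr1] for all $n$. Croke's constant is smaller than the conjectured one by a factor of order $(2n/\pi)^{n/2}$.
- Croke proved the first bound for metrics $dr^2+F(r,\theta)^2d\theta^2$ with $n\ge3$ [Cr2]. He proved the second on average over the center [Cr3].
- For surfaces the conjectured constant in the first bound is $8/\pi$. Croke [Cr6] obtained $(8-\pi)/2$. Chambers, Croke, Liokumovich and Wen [CCLW] obtained $8/\pi$ when $R$ is at most half the convexity radius.

We prove the conjecture and find the sharp bound at all intermediate radii.

**Theorem A.** *Suppose $\operatorname{inj}(M)\ge\pi$, and let $p\in M$.*

*(a) If $0<R\le\pi/2$, then*
$$\operatorname{Vol}B(p,R)\ge\frac{\alpha_n}{2}\Big(\frac{2R}{\pi}\Big)^n,\qquad \operatorname{Area}\partial B(p,R)\ge\alpha_{n-1}\Big(\frac{2R}{\pi}\Big)^{n-1}.$$
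*Equality holds in either inequality if and only if $B(p,R)$ is a round hemisphere. The bounds are optimal for every $R$, even among manifolds with $\operatorname{inj}=\infty$.*

*(b) If $\pi/2\le R\le\pi$, then*
$$\operatorname{Vol}B(p,R)\ge\alpha_{n-1}\int_0^R\sin^{n-1}t\,dt .$$
*Equality holds if and only if $B(p,R)$ is isometric to a ball of radius $R$ in the unit sphere. For $R=\pi$, this means that $M$ is the unit sphere.*

The conjecture follows by rescaling. Part (b) is Günther's comparison inequality for $R\ge\pi/2$, with the curvature hypothesis removed.

**Corollary 1.** *A closed manifold with $\operatorname{inj}(M)\ge\pi$ and $\operatorname{Vol}M\le\frac32\alpha_n$ is homeomorphic to $S^n$.*

Croke [Cr4] proved such a theorem with a pinching constant depending on $n$. The constant $3/2$ was known under curvature hypotheses [CI].

### The asymptotic problem

Recall that $\operatorname{inj}(M)=\infty$ exactly when $M$ is simply connected and has no conjugate points.

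**Theorem B.** *If $M$ is simply connected and has no conjugate points, then*
$$\Theta(M)=\lim_{R\to\infty}\frac{\operatorname{Vol}B(p,R)}{\omega_nR^n}$$
*exists in $[1,\infty]$. Moreover, $\Theta(M)=1$ if and only if $M$ is isometric to $\mathbb R^n$.*

The inequality and its equality case, stated for the lower limit, were known for universal covers of closed manifolds [Cr5] and for $n=2$ [BE]. For $n=2$, existence of the limit follows from [CG, §3].

**Corollary 2.** *A metric $g$ on $\mathbb R^n$ without conjugate points, with $g_{ij}(x)\to\delta_{ij}$ as $|x|\to\infty$, is flat.*

Indeed, such a metric has $\Theta=1$. Guillarmou, Mazzucchelli and Tzou [GMT] proved this assuming decay of order greater than $2$ and an asymptotic expansion at infinity.

**Theorem C.** *Let $M$ be as in Theorem B, with $\Theta(M)<\infty$. Suppose that the curvature tensor and each of its covariant derivatives are bounded. Then there are points $x_j$ such that $(M,x_j)$ converges smoothly to Euclidean space.*

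**Corollary 3.** *Let $g$ be a uniformly positive definite metric on $\mathbb R^n$ whose coefficients are Bohr almost periodic and have bounded derivatives of all orders. If $g$ has no conjugate points, then it is flat.*

The periodic case is Hopf's conjecture, proved by Burago and Ivanov [BI]. We do not use their theorem.

### Method

We compare the geodesics passing near $p$ with those of the rotationally symmetric metric whose distance spheres have the same areas. A rearrangement shows that the actual geodesics are, on average, at least as long. An Abel-type identity converts this into volume bounds.

The use of Santaló's formula follows [Cr1]. Our starting point was [CG, §2], which combines the triangle inequality along a line with the distribution of its angle to the radial direction. The Abel integrals are those familiar from surfaces of revolution [Bes, Ch. 4].

## 2. Rearranging the geodesic flow

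Fix $p$. Put $k=n-1$, $\rho=d(p,\cdot)$ and $B_t=B(p,t)$. For $0<t<\operatorname{inj}(M)$, define $f$ and $v$ by
$$\operatorname{Area}\partial B_t=\alpha_{n-1}f(t)^k,\qquad v(t)=\int_0^tf^k=\frac{\operatorname{Vol}B_t}{\alpha_{n-1}}.$$
Then $f$ is smooth and positive, and $f(t)/t\to1$ as $t\to0$. For a unit vector $\xi$ based on one of these spheres, define $\theta\in[0,\pi/2]$ and $J$ by
$$\cos\theta=|d\rho(\xi)|,\qquad J=f(\rho)\sin\theta .$$
For a rotationally symmetric metric, $J$ is Clairaut's integral. In general it is not conserved.

Set
$$m(b)=\frac{b^k}{k},\qquad T(b,x)=\int_0^{\min(b,x)}\frac{y^{k-1}\,dy}{\sqrt{1-y^2/x^2}},\qquad \kappa=T(1,1).$$
Then
$$T(b,x)\le\kappa\min(b,x)^k,\qquad T(b,x)=\kappa x^k\iff x\le b. \tag{1}$$
For $0<y<1$ we have $\int_{\arcsin y}^{\pi/2}(1-y^2/\sin^2t)^{-1/2}dt=\pi/2$. Hence
$$\int_0^{\pi/2}T(b,\sin t)\,dt=\frac\pi2m(\min(b,1)),\qquad \kappa\int_0^{\pi/2}\sin^kt\,dt=\frac\pi2m(1). \tag{2}$$

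Let $\mathcal L$ be Liouville measure on the unit tangent bundle $SM$, divided by $2\alpha_{n-1}\alpha_{n-2}$. Write $d\mathcal L=d\mathcal L_t\,dt$, where $\mathcal L_t$ lives on the unit vectors based on $\partial B_t$. Under $\mathcal L_t$, the angle $\theta$ has distribution $f(t)^k\sin^{k-1}\theta\,d\theta$. So $\mathcal L_t$ has total mass $\kappa f(t)^k$, and
$$\mathcal L_t\{J<b\}=T(b,f(t)),\qquad \int_{\{J<b\}}\cos\theta\,d\mathcal L_t=m(\min(b,f(t))). \tag{3}$$

Let $R<\operatorname{inj}(M)$. A *chord* of $B_R$ is an oriented unit-speed geodesic segment with endpoints on $\partial B_R$ and interior in $B_R$. Identify chords with their initial vectors, and give them the measure $d\mu=2\cos\theta\,d\mathcal L_R$. For a Borel set $H$ of chords, let $\widehat H\subset SB_R$ be the set of their tangent vectors. Santaló's formula reads
$$\int_{\widehat H}\chi\,d\mathcal L=\frac12\int_H\int\chi(\dot\gamma(u))\,du\,d\mu(\gamma)\qquad(\chi\ge0). \tag{4}$$
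No convexity is needed. The vectors whose geodesics are somewhere tangent to a given distance sphere form a null set, because they are the flow-out of a submanifold of codimension two.

If $\operatorname{inj}(M)=\infty$, we also allow $R=\infty$. Chords are then complete oriented geodesics. The geodesic flow is free and proper, and $\mu$ is the measure on its orbit space for which (4) holds.

Now let $0<r<R$, and suppose that every geodesic through $B_r$ leaves $B_R$ in both directions. For $R=\infty$ no assumption is needed. Let $H$ be the set of chords of $B_R$ that meet $B_r$. Associate to the pair $(r,R)$ the quantities $b,\tau,\delta$ defined by
$$m(b)=\mu(H),\qquad \tau(t)=\mathcal L_t(\widehat H),\qquad \delta=\int_0^R\big(\tau(t)-T(b,f(t))\big)\,dt .$$

**Lemma 1.**

*(i) We have $\tau=\kappa f^k$ on $(0,r)$, and $f\ge b$ on $[r,R]$.*

*(ii) Put $c(t)=(1-b^2/f(t)^2)_+^{1/2}$. For almost every $t\in(0,R)$,*
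$$\tau(t)-T(b,f(t))\ \ge\ \int_{\widehat H\,\triangle\,\{J<b\}}|\cos\theta-c(t)|\,d\mathcal L_t\ \ge\ 0 .$$

*(iii) Suppose $R=R(r)$ is continuous and the chords in $H$ have uniformly bounded lengths, or that $R=\infty$. Then $b$ depends continuously on $r$.*

*Proof.* (i) The first assertion holds because $SB_r\subset\widehat H$. Along a chord in $H$, the function $\rho$ descends from $R$ to below $r$ and returns. Applying (4) to $\chi_0(\rho)\cos\theta$, for arbitrary $\chi_0\ge0$ supported in $(r,R)$, therefore gives
$$\int_{\widehat H}\cos\theta\,d\mathcal L_t\ge\mu(H)=m(b)\qquad\text{for a.e. }t\in(r,R). \tag{5}$$
The left side is at most $m(f(t))$. Thus $b$ is finite, and $f\ge b$ on $[r,R]$ by continuity.

(ii) Write $\Delta$ for the symmetric difference. For $t<r$ we have $\tau-T=\mathcal L_t(\Delta)$, which suffices. For $t>r$ we have $\{J<b\}=\{\cos\theta>c\}$, so (3) and (5) give
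$$\int_\Delta|\cos\theta-c|\,d\mathcal L_t=\int(\mathbf 1_{\{J<b\}}-\mathbf 1_{\widehat H})(\cos\theta-c)\,d\mathcal L_t\le c\,(\tau-T).$$
If $0<c\le1$, the assertion follows. If $c=0$, then $\Delta$ is $\mathcal L_t$-null and $\tau=T$.

(iii) Suppose the lengths are at most $D$. Let $L(\xi)$ be the length of the chord through $\xi$. By (4),
$$\mu(H)=2\int\frac{\mathbf 1_{\widehat H}}{L}\,d\mathcal L,\qquad 2(R-r)\le L\le D\ \text{ on }\widehat H .$$
Fix $r_0$. Discard the null set of vectors that are based on $\partial B_{R(r_0)}$, or whose geodesics are somewhere tangent to $\partial B_{r_0}$ or $\partial B_{R(r_0)}$. For any remaining vector, the integrand depends only on its geodesic for times $|u|\le D+1$. By transversality it is continuous in $r$ at $r_0$. Dominated convergence applies.

If $R=\infty$, then $\mu(H)$ is the distribution function of the distance from $p$ to a geodesic. It has no jumps, because geodesics at distance exactly $r$ are tangent to $\partial B_r$. ∎

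Let $X$ denote the geodesic vector field.

**Lemma 2.**

*(i) If $\delta=0$, then $f\le b$ on $(0,r]$ and $f(r)=b$. Moreover, $X(J^2)=0$ on $\{J=b\}\cap SB_R$.*

*(ii) If $X(J^2)=0$ on a dense subset of $S(B_R\setminus\{p\})$, then $g=d\rho^2+f(\rho)^2g_{S^{n-1}}$ on $B_R$.*

*Proof.* (i) We have $\tau=T(b,f)$ almost everywhere, so the statements about $f$ follow from (1) and Lemma 1(i). By Lemma 1(ii), $\widehat H=\{J<b\}$ in $SB_R$ up to a null set.

Suppose $X(J^2)\ne0$ at a vector with $J=b$. Then a short flow, forward or backward and staying in $SB_R$, carries a nonempty open subset of $\{J<b\}$ into $\{J>b\}$. This is impossible, since the flow preserves both $\mathcal L$ and membership in $\widehat H$.

(ii) We compute
$$X(J^2)(\xi)=2f^2\,d\rho(\xi)\Big(\frac{f'}f\sin^2\theta-\operatorname{Hess}\rho(\xi,\xi)\Big).$$
Hence $\operatorname{Hess}\rho=(f'/f)(g-d\rho^2)$. In polar coordinates $g=d\rho^2+g_\rho$, this says that $f^{-2}g_\rho$ is independent of $\rho$. Its limit at $\rho=0$ is the round metric. ∎

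## 3. A sum rule

We use two elementary integrals:
$$\int_0^x\frac{dy}{(a^2+y^2)\sqrt{1-y^2/x^2}}=\frac{\pi x}{2a\sqrt{a^2+x^2}}, \tag{6}$$
$$\int_z^x\frac{z\,dy}{y\sqrt{y^2-z^2}\sqrt{1-y^2/x^2}}=\frac\pi2\qquad(0<z<x). \tag{7}$$
They follow from the substitutions $y=x\sin u$ and $u=y^{-2}$, respectively.

In this section $R<\operatorname{inj}(M)$, and $d\nu=w(t)\,dt$ is a measure on $(0,R)$ with $0<w\le1$ and $w=1$ near $0$. Define
$$W(b)=\int\big(m(b)-T(b,f)\big)\,d\nu,\qquad \Phi(a)=\frac1a\int\Big(1-\frac f{\sqrt{a^2+f^2}}\Big)d\nu, \tag{8}$$
$$q_a(b)=-\frac{\partial}{\partial b}\,\frac{b^{1-k}}{a^2+b^2}=\frac{(k-1)b^{-k}}{a^2+b^2}+\frac{2b^{2-k}}{(a^2+b^2)^2}.$$
As $a$ increases from $0$ to $\infty$, the kernel $q_a(b)$ decreases from $nb^{-n-1}$ to $0$.

**Lemma 3.** *We have $\Phi(a)=\frac2\pi\int_0^\infty Wq_a\,db$ and $\Phi(0+)=1$. In particular, if $W\ge0$, then*
$$\int_0^\infty \frac{W(b)}{b^{n+1}}\,db=\frac{\pi}{2n}. \tag{9}$$

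*Proof.* By Tonelli's theorem,
$$\int_0^\infty m(b)\,q_a(b)\,db=\int_0^\infty\frac{dy}{a^2+y^2}=\frac{\pi}{2a},$$
and $\int_0^\infty T(b,x)q_a(b)\,db$ is the integral (6). This gives the first identity.

In the definition of $\Phi$, substitute $t=au$. We have $f(au)/a\to u$ as $a\to0$, and $f(t)/t$ has a positive lower bound on $(0,R]$. Dominated convergence gives
$$\Phi(0+)=\int_0^\infty\Big(1-\frac u{\sqrt{1+u^2}}\Big)du=1 .$$
Monotone convergence now gives (9). ∎

**Lemma 4.** *Suppose $\nu$ has mass $\pi/2$ and $W\ge0$. Then*
$$\int f^k\,d\nu\ge\int_0^{\pi/2}\sin^kt\,dt .$$
*If equality holds, then $W=0$ on $(0,1]$, $f\le1$ on $(0,R]$, and $\nu\{f>z\}=\arccos z$ for $0<z<1$.*

*Proof.* Define $\beta$ by $\kappa\int f^kd\nu=\frac\pi2m(\beta)$. By (1) and the hypothesis,
$$W(b)\ge\tfrac\pi2\big(m(b)-m(\beta)\big)_+. \tag{10}$$
Inserting this in (9) gives $\frac{\pi}{2n}\ge\frac{\pi}{2n\beta}$. Thus $\beta\ge1$, which by (2) is the required inequality.

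If $\beta=1$, then (10) is an equality for all $b$, by continuity. So $\int T(b,f)\,d\nu=\frac\pi2m(\min(b,1))$. Differentiating,
$$\int_{\{f>y\}}\frac{d\nu}{\sqrt{1-y^2/f^2}}=\frac\pi2\mathbf 1_{\{y<1\}}\qquad\text{for a.e. }y.$$
Multiply by $z/(y\sqrt{y^2-z^2})$, integrate over $y>z$, and use (7). This gives $\nu\{f>z\}=\arccos z$ for $z<1$, and $\nu\{f>1\}=0$. ∎

The next lemma is needed only for Theorem A(b).

**Lemma 5.** *Assume the hypotheses of Lemma 4. Let $0<s<\pi/2$ and $z_0>0$ be such that $w=1$ on $(0,s)$, $f\ge z_0$ on $[s,R]$, and*
$$W(b)\ge\int_0^s\big(\kappa f^k-T(b,f)\big)\,dt\qquad\text{for all }b\ge z_0. \tag{11}$$
*Then $\int_{\{t>s\}}f^k\,d\nu\ge\int_s^{\pi/2}\sin^kt\,dt$.*

*Proof.* For $b\ge z_0$, condition (11) and Lemma 4 give
$$\int_{\{t>s\}}\big(\kappa f^k-T(b,f)\big)d\nu\ \ge\ \kappa\int f^kd\nu-\frac\pi2m(b)\ \ge\ \frac\pi2\big(m(1)-m(b)\big).$$
The left side is also nonnegative. By (2), therefore,
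$$\int_{\{t>s\}}\big(\kappa f^k-T(b,f)\big)d\nu\ge\int_0^{\pi/2}\big(\kappa\sin^kt-T(b,\sin t)\big)dt. \tag{12}$$
For $y\ge z_0$ put
$$G(y)=\int_{z_0/y}^1\frac{u^k\,du}{\sqrt{1-u^2}}=y^{-k}\int_{z_0}^y\frac{z^k\,dz}{\sqrt{y^2-z^2}} .$$
This function is increasing and absolutely continuous, with $G(z_0)=0$. By Tonelli's theorem and (7), for $x\ge z_0$,
$$\int_{z_0}^\infty G'(b)\big(\kappa x^k-T(b,x)\big)db=\int_{z_0}^x\frac{G(y)y^{k-1}\,dy}{\sqrt{1-y^2/x^2}}=\frac\pi{2k}(x^k-z_0^k).$$
For $x<z_0$ the left side is zero. Integrating (12) against $G'$ yields
$$\int_{\{t>s\}}(f^k-z_0^k)\,d\nu\ge\int_0^{\pi/2}(\sin^kt-z_0^k)_+\,dt\ge\int_s^{\pi/2}(\sin^kt-z_0^k)\,dt .$$
Since $\nu\{t>s\}=\pi/2-s$, the terms containing $z_0$ cancel. ∎

## 4. Proof of Theorem A(a)

Rescale so that $R=\pi/2$. We still have $\operatorname{inj}(M)\ge\pi$. Take $d\nu=dt$ on $(0,\pi/2)$.

**The inequalities.** A geodesic segment of length $\pi$ minimizes, so it cannot lie in the open ball $B_R$. Hence geodesics leave $B_R$ in both directions, and every chord has length at most $\pi$.

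Write $b(r),\tau_r,\delta_r$ for the quantities associated to $(r,R)$. By (4),
$$\int_0^{\pi/2}\tau_r\,dt\le\frac\pi2m(b(r)),\qquad\text{and so}\qquad W(b(r))\ge\delta_r\ge0 .$$
The function $b(r)$ is continuous and nondecreasing, and $b(r)\le f(r)\to0$ as $r\to0$. Let $b_*$ be its limit as $r\to\pi/2$. Then $W\ge0$ on $(0,b_*)$.

Letting $r\to\pi/2$ and using Lemma 1(i), we also get
$$\kappa\, v(\pi/2)\le\frac\pi2m(b_*)\le\frac\pi2m(f(\pi/2)). \tag{13}$$
By (1), this gives $W\ge0$ on $[b_*,\infty)$ as well. Lemma 4 now gives the volume inequality. Combining it with (2) and (13) gives $f(\pi/2)\ge1$, which is the area inequality.

**Equality.** By (13), equality for area implies equality for volume. Assume the latter. Lemma 4 gives $b(r)\le f(r)\le1$ and $W(b(r))=0$. Thus $\delta_r=0$ for every $r$.

By Lemma 2(i), $f(r)=b(r)$, so $f$ is nondecreasing. The distribution found in Lemma 4 then forces $f=\sin$. Every value in $(0,1)$ is therefore some $b(r)$, and $X(J^2)=0$ wherever $0<J<1$. By Lemma 2(ii), the ball is a hemisphere. The converse is clear.

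**Optimality.** We use a construction of the kind introduced by Gulliver [Gu]. Fix a small $\varepsilon>0$. Let $Q$ be smooth and nondecreasing, equal to $-1$ on $[0,\frac\pi2-3\varepsilon]$ and to a large constant $K$ on $[\frac\pi2-2\varepsilon,\infty)$. Solve $F''=QF$ with $F(0)=0$, $F'(0)=1$, and give $\mathbb R^n$ the metric $d\rho^2+F^2g_{S^{n-1}}$.

We have $F'>0$, and $F'/F\ge\cot\rho$ for $\rho<\pi/2$. The sectional curvatures lie between $-Q$ and
$$\frac{1-F'^2}{F^2}=-\frac1{F^2}\int_0^\rho Q\,d(F^2).$$
They are at most $1$ everywhere. For large $K$ they are at most $-\cot^2\varepsilon$ outside $B_{\pi/2-\varepsilon}$.

Along a geodesic, $\rho$ is convex, and $(\cos\rho)''\le-\cos\rho$ while $\rho<\pi/2$. So after a time shift the geodesic can lie in $B_{\pi/2-\varepsilon}$ only for $|u|<\pi/2-\varepsilon$. Let $y=\cos u$ on this interval, and continue $y$ to a positive $C^1$ function by exponentials decaying at rate $\cot\varepsilon$. The sectional curvatures along the geodesic are at most $-y''/y$, so Sturm comparison excludes conjugate points.

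This manifold has $\operatorname{inj}=\infty$ and contains a spherical cap of radius $\pi/2-3\varepsilon$. Rescaling and letting $\varepsilon\to0$ proves optimality. ∎

*Proof of Corollary 1.* Suppose $M$ contains three disjoint balls of radius $\pi/2$. By Theorem A(a), they are hemispheres and their union has full measure. Then $M$ has constant curvature $1$ and volume $\frac32\alpha_n$, which is impossible.

A maximal set of points at mutual distances at least $\pi$ therefore has at most two elements. So $M$ is covered by two balls of radius $\pi$, each diffeomorphic to $\mathbb R^n$. By Brown's generalized Schoenflies theorem [Br], a closed manifold that is the union of two open cells is homeomorphic to a sphere. ∎

## 5. Proof of Theorem A(b)

The following observation replaces the bound on chord lengths.

**Lemma 6.** *Suppose $\operatorname{inj}(M)\ge\pi$, $0<\sigma\le\pi/2$, and $\gamma$ is a geodesic with $\gamma(0)\in B_\sigma$. Let $I$ be the component of $\gamma^{-1}(B_{\pi-\sigma})$ containing $0$, and let $E=I\cap\gamma^{-1}(B_\sigma)$. Then $|I|+|E|\le2\pi$.*

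*Proof.* For $u\in E$ we have $\rho(\gamma(u\pm\pi))\ge\pi-\rho(\gamma(u))>\pi-\sigma$. Hence $I\subset(u-\pi,u+\pi)$ for every $u\in E$. It follows that $|I|\le2\pi-(\sup E-\inf E)\le2\pi-|E|$. ∎

**The inequality for $\pi/2<R<\pi$.** Put $s=\pi-R$ and $U(t)=v(t)+v(\pi-t)$. Let $e$ be the smallest minimizer of $U$ on $[s,\pi/2]$. We apply Section 3 on $(0,\pi-e)$ with
$$d\nu=\tfrac12\big(\mathbf 1_{(0,e)}+\mathbf 1_{(0,\pi-e)}\big)\,dt,$$
which has mass $\pi/2$.

For $0<r<\pi/2$ put $\sigma=\max(r,e)$. Let $b(r),\tau_r,\delta_r$ be associated to the pair $(r,\pi-\sigma)$. By Lemmas 6 and 1, these are defined, $b(r)$ is continuous, and $b(0+)=0$. Lemma 6 and (4) give
$$\int_0^\sigma\tau_r\,dt+\int_0^{\pi-\sigma}\tau_r\,dt\le\pi\, m(b(r)). \tag{14}$$

If $r\le e$, the left side is $2\int\tau_r\,d\nu$. If $r>e$, extend $\tau_r$ by $\kappa f^k$ on $[\pi-r,\pi-e)$. Then $2\int\tau_r\,d\nu$ minus the left side of (14) equals $\kappa(U(e)-U(r))\le0$. In both cases
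$$\int\tau_r\,d\nu\le\frac\pi2m(b(r)),\qquad\text{that is,}\qquad W(b(r))\ge\int\big(\tau_r-T(b(r),f)\big)\,d\nu. \tag{15}$$
The last integrand is nonnegative. Also, $\tau_r=\kappa f^k$ outside $[r,\pi-r]$.

Put $z_0=b(s)$. By Lemma 1(i), $f\ge z_0$ on $[s,\pi-e]$. Every number in $(0,z_0]$ is a value of $b(\cdot)$, so $W\ge0$ there.

Now let $b\ge z_0$. If $b=b(r)$ for some $r\in[s,\pi/2)$, then (15) implies (11). Otherwise $b>b(r)$ for all such $r$, by continuity. Letting $r\to\pi/2$ in (15) then gives $\kappa\int f^kd\nu\le\frac\pi2m(b)$, which again implies (11). In particular $W\ge0$ everywhere.

Lemmas 4 and 5 now yield
$$\begin{aligned}
v(R)=U(s)-v(s)&\ge U(e)-v(s)=\int f^kd\nu+\int_{\{t>s\}}f^kd\nu\\
&\ge\int_0^{\pi/2}\sin^kt\,dt+\int_s^{\pi/2}\sin^kt\,dt=\int_0^R\sin^kt\,dt .
\end{aligned}$$

**Equality.** Equality forces $U(s)=U(e)$, so $e=s$. It also forces equality in Lemma 4. Thus $b(r)\le f(r)\le1$ and $W(b(r))=0$, so the last integrand in (15) vanishes almost everywhere.

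In particular $\delta_r=0$. By Lemma 2(i), $f(r)=b(r)$ and $f$ is nondecreasing on $(0,\pi/2)$. For $r>s$, the vanishing also gives $f\le b(r)$ on $(\pi-r,R)$, while Lemma 1(i) gives $f\ge b(r)$ on $[r,\pi-r]$. Hence $f(\pi-r)=f(r)$.

So $f$ has the same distribution under $\nu$ as under $dt$ on $(0,\pi/2)$. Lemma 4 then gives $f=\sin$ on $(0,R)$.

Consider a vector at radius $t<R$ with $0<J<\sin t$. Write $J=\sin r$ with $r<\min(t,\pi-t)$. Then $t<\pi-\max(r,s)$, so Lemma 2(i) gives $X(J^2)=0$ at this vector. By Lemma 2(ii), $B_R$ is a spherical ball.

**The case $R=\pi$.** For every geodesic $\gamma$ with $\gamma(0)=p$, the ball $B_\pi$ contains the two disjoint balls $B(\gamma(\pm\pi/2),\pi/2)$. Part (a) gives the inequality.

In the equality case all these balls are hemispheres. They cover $B_\pi\setminus\{p\}$, so $B_\pi$ has curvature $1$ and is a unit sphere minus a point. Its boundary in $M$ is a single point, which cannot disconnect $M$. Hence $M$ is the unit sphere. ∎

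## 6. Proof of Theorem B

Now $\operatorname{inj}(M)=\infty$. Theorem A(a), rescaled, gives
$$f(t)\ge 2t/\pi,\qquad \kappa\, v(t)\ge t\,m(2t/\pi). \tag{16}$$

**Step 1: a monotonicity formula.** We have
$$|m(b)-T(b,x)|\le Cb^k\min(1,b^2/x^2),\qquad\text{so}\qquad\int_0^\infty|m(b)-T(b,f)|\,dt\le C'b^n. \tag{17}$$
We may therefore define $W$ and $\Phi$ by (8) with $d\nu=dt$ on $(0,\infty)$. The function $W$ is continuous. By (16), the proof that $\Phi(0+)=1$ is unchanged.

Let $b(r),\tau_r,\delta_r$ be associated to $(r,\infty)$. Every geodesic minimizes, so it spends time at most $2R$ in $B_R$. By (4), $\int_0^R\tau_r\le R\,m(b(r))$ for every $R$. Taking $R=r$, and letting $R\to\infty$, gives respectively
$$\kappa\, v(r)\le r\,m(b(r)),\qquad W(b(r))\ge\delta_r\ge0. \tag{18}$$
In particular $2r/\pi\le b(r)\le f(r)$. The continuous function $b(r)$ thus takes every positive value, and $W\ge0$.

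For $0<a<a'$, the function $b^n(q_a-q_{a'})$ is integrable on $(0,\infty)$. Apply Lemma 3 on $(0,R)$ and let $R\to\infty$, using (17) for domination. We obtain
$$\Phi(a)-\Phi(a')=\frac2\pi\int_0^\infty W\,(q_a-q_{a'})\,db\ \ge0 .$$
So $\Phi$ is nonincreasing, with a limit $\lambda\in[0,1]$ at infinity. By monotone convergence,
$$1-\lambda=\frac{2n}\pi\int_0^\infty\frac{W(b)}{b^{n+1}}\,db. \tag{19}$$
We shall show that $\Theta(M)=\lambda^{-k}$.

**Step 2: the distribution of $f$.** Let $N(x)=|\{t:f(t)\le x\}|$. By (16), $N(x)\le\pi x/2$. Tonelli's theorem gives
$$\Phi(a)=\int_0^\infty\frac{a\,N(x)}{(a^2+x^2)^{3/2}}\,dx. \tag{20}$$
This transform sends the function $\lambda x$ to the constant $\lambda$.

The transform is injective, up to null sets, on functions bounded in absolute value by a multiple of $x$. Indeed, suppose the transform of $Z$ vanishes. Divide by $a$ and differentiate repeatedly in $a^2$ at $a=1$. This shows that the finite measure $Z(x)(1+x^2)^{-3/2}dx$ annihilates all polynomials in $(1+x^2)^{-1}$. By the Weierstrass theorem it is zero.

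Put $N_R(x)=N(Rx)/R$. Its transform is $a\mapsto\Phi(Ra)$. By Helly's theorem and dominated convergence, every sequence $R\to\infty$ has a subsequence along which $N_R$ converges to a monotone function with transform $\lambda$. That function must be $\lambda x$. Hence
$$N(x)/x\to\lambda\qquad(x\to\infty). \tag{21}$$

**Step 3: the volume ratio.** We have
$$v(R)=\int_0^\infty kx^{k-1}\,|\{t<R:f(t)>x\}|\,dx\ge\int_0^\infty kx^{k-1}(R-N(x))_+\,dx .$$
If $\lambda=0$, then (21) and Fatou's lemma give $v(R)/R^n\to\infty$.

Suppose $\lambda>0$. By scaling,
$$b^{-n}W(b)=\int_0^\infty\big(m(1)-T(1,y)\big)\,dN_b(y).$$
The integrand is bounded, continuous and $O(y^{-2})$. Also $N_b(y)\le\pi y/2$ and $N_b(y)\to\lambda y$. So this expression has a limit as $b\to\infty$, and by (19) the limit is zero.

Write $b=b(r)$. From (1) and (18),
$$\kappa\int_0^r(f^k-b^k)_+\,dt\le\delta_r\le W(b)=o(b^n). \tag{22}$$
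For fixed $\varepsilon\in(0,1)$, this gives $r\le N((1+\varepsilon)b)+o(b)$. Since $f\ge b$ on $[r,\infty)$, we also have $N((1-\varepsilon)b)\le r$. By (21),
$$b(r)/r\to1/\lambda. \tag{23}$$
For $x<b$, the set $\{f\le x\}$ lies in $(0,r)$. Therefore (21)–(23) give
$$v(r)=\int_0^bkx^{k-1}(r-N(x))\,dx+\int_0^r(f^k-b^k)_+\,dt=\frac{\lambda^{-k}}n\,r^n+o(r^n).$$
Since $\operatorname{Vol}B_r=n\omega_nv(r)$, the limit $\Theta(M)$ exists and equals $\lambda^{-k}\in[1,\infty]$.

**Step 4: rigidity.** If $\Theta(M)=1$, then $\lambda=1$, so $\Phi\equiv1$. Injectivity of (20) gives $N(x)=x$. By (19) and (18), $\delta_r=0$ for every $r$.

Lemma 2(i) shows that $f(r)=b(r)$ is nondecreasing, so $f(t)=t$. It also shows that $X(J^2)=0$ wherever $J>0$. By Lemma 2(ii), $M$ is Euclidean. The converse is clear. ∎

## 7. Proof of Theorem C

We keep the notation of Section 6. Here $\lambda>0$.

**Step 1: a uniform volume bound.** The number $\Theta(M)$, and hence $\lambda$, is independent of $p$. Let $b=b(r)$. In (20), use $N(x)\le r$ for $x<b$ and $N(x)\le\pi x/2$ otherwise. This gives
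$$\lambda\le\Phi(a)\le\frac ra+\frac{\pi a}{2b}.$$
Taking $a=2r/\lambda$ gives $b\le2\pi r/\lambda^2$. By (18),
$$\operatorname{Vol}B(x,r)\le Cr^n\qquad\text{for all }x\in M,\ r>0. \tag{24}$$

**Step 2: an approximate conservation law.** Let $\iota(\xi)$ be the distance from $p$ to the complete geodesic tangent to $\xi$. This function is flow-invariant. We claim that
$$\int_{SB_R}|\iota-\rho\sin\theta|\,d\mathcal L=o(R^{n+1}). \tag{25}$$

We know that $f(t)\ge b(t)\sim t/\lambda$ and $v(R)\sim\lambda^{-k}R^n/n$. Hence
$$\int_0^R|f^k-(t/\lambda)^k|\,dt=o(R^n).$$
Give $SB_R$ the measure $R^{-n}\mathcal L$. It follows that $\lambda f(\rho)/\rho\to1$ in measure, and that the joint density of $(\rho/R,\theta)$ converges in $L^1$.

Fix $z\in(0,1)$, and put $r=zR$ and $c_0=(1-r^2/\rho^2)_+^{1/2}$. By (23), the function $c$ of Lemma 1 satisfies $c(\rho)-c_0\to0$ in measure. Up to null sets,
$$\widehat H=\{\iota<r\},\qquad\{J<b(r)\}=\{\cos\theta>c\},\qquad\{\rho\sin\theta<r\}=\{\cos\theta>c_0\}.$$

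By convergence of the densities, the set $\{|\cos\theta-c_0|\le2\varepsilon\}$ has measure at most $\eta(\varepsilon)+o(1)$, where $\eta(\varepsilon)\to0$ as $\varepsilon\to0$. Off this set and another of measure $o(1)$, the number $\cos\theta-c$ has the sign of $\cos\theta-c_0$ and has absolute value at least $\varepsilon$. Lemma 1(ii) therefore bounds the measure of $\{\iota<zR\}\triangle\{\rho\sin\theta<zR\}$ by
$$\frac{\delta_r}{\varepsilon R^n}+\eta(\varepsilon)+o(1).$$
By (22), $\delta_r=o(R^n)$. Since $\varepsilon$ is arbitrary, this measure tends to zero. Both $\iota$ and $\rho\sin\theta$ take values in $[0,R]$, so integration over $z$ proves (25).

**Step 3: a limit that splits.** Put $\psi=|\sin\theta-\iota/\rho|$. By (25), its integral over $S(B_R\setminus B_{R/4})$ is $o(R^n)$. By Theorem B, the annulus $B_{3R/4}\setminus B_{R/2}$ has volume comparable to $R^n$. Averaging over centers in this annulus and using (24), we find points $x_j$ with
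$$\rho(x_j)\ge j^2,\qquad\int_{SB(x_j,j)}\psi\,d\mathcal L\le1/j. \tag{26}$$

By Cheeger–Gromov compactness, a subsequence of $(M,x_j)$ converges smoothly to a pointed manifold $M'$. All geodesics of $M'$ minimize, and $M'$ inherits (24) and the curvature bounds.

Suppose the sectional curvature of $M$ is at least $-A^2$, with $A>0$. The shape operators $S$ of the spheres about $p$ exist at all radii and satisfy $S'+S^2\le A^2$. Riccati comparison gives $-A\le S\le A\coth(A\rho)$. So, along a further subsequence, $\rho-\rho(x_j)$ converges in $C^1_{\rm loc}$ to a function $h$ on $M'$ with $|\nabla h|=1$.

Since $\iota$ is flow-invariant and $\iota\le\rho$, the function $\iota/\rho$ changes by $O(1/\rho)$ along geodesic segments of bounded length. By (26) and invariance of $\mathcal L$, the limit $(1-dh(\xi)^2)^{1/2}$ of $\sin\theta$ is flow-invariant.

Along each geodesic of $M'$, the continuous function $dh(\dot\gamma)$ thus has constant absolute value, and is therefore constant. Hence $h$ is affine in normal coordinates, so it is smooth with $\operatorname{Hess}h=0$. It follows that $M'=M''\times\mathbb R$ isometrically.

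**Step 4: induction.** If $n=2$, then $M'$ is flat. Otherwise $M''$ has infinite injectivity radius and the same curvature bounds. By (24), its balls have volume at most $C'r^{n-1}$. By induction on the dimension, $\mathbb R^{n-1}$ is a pointed limit of $M''$. So $\mathbb R^n$ is a pointed limit of $M'$, and a diagonal argument makes it a pointed limit of $M$. ∎

*Proof of Corollary 3.* The metric is bi-Lipschitz to the Euclidean one, so $\Theta<\infty$ and Theorem C applies. Thus $|\mathrm{Rm}|^2$ is arbitrarily small on arbitrarily large balls.

A uniformly continuous derivative of an almost periodic function is almost periodic. Hence $|\mathrm{Rm}|^2$ is almost periodic. If it were positive at some point, it would exceed half that value somewhere in every sufficiently large ball. So it vanishes identically. ∎
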